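# A counterexample to the PL form of Gromov's linear null-cobordism conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge 16$ divisible by $4$, we construct null-cobordant oriented manifolds $M_k$ that can be triangulated with $O(k)$ simplices, although every oriented PL manifold bounded by $M_k$ needs at least $ck^2$ simplices. This disproves both the linear and the almost linear conjecture for oriented PL cobordism. We also show that the largest Pontryagin number of a manifold with $V$ simplices is $e^{\Theta(V)}$ in dimensions $8,12,16,\dots$.

## 1. Introduction

A *triangulated manifold* is a finite simplicial complex $X$ that is a PL manifold. Write $|X|$ for its number of top-dimensional simplices. For a compact PL manifold $M$, let $\Delta(M)$ be the minimum of this number over all PL triangulations of $M$. If $M$ is closed, oriented and null-cobordant, put
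$$\operatorname{Fill}(M)=\min\{\Delta(W): W\text{ a compact oriented PL manifold},\ \partial W\cong M\}.$$
The triangulation of $W$ need not extend any given triangulation of $M$, and vertex degrees are unrestricted.

Gromov [G96, G99] conjectured that the complexity of a null-cobordism can be bounded linearly in that of its boundary. For smooth manifolds he measured complexity by the volume of a metric of bounded geometry. The PL form of the problem is the following; see [CL, Li, LW, MW].

> **Problem.** Is $\operatorname{Fill}(M)\le C(n)\,\Delta(M)$ for every null-cobordant PL $n$-manifold $M$?

Lim and Weinberger [LW] proposed that the growth is linear or almost linear. The problem is recorded as open by Cha and Lim [CL] and, in September 2026, by Lim [Li].

### Previous results

- Costantino and Thurston [CT] proved a quadratic upper bound for $n=3$.
- Chambers, Dotterrer, Manin and Weinberger [CDMW, with its appendix] proved the upper bound $O(V^{1+\varepsilon})$ for Riemannian manifolds of bounded geometry and volume $V$.
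- Manin and Weinberger [MW] proved the upper bound $O(V^{1+\varepsilon})$ for triangulations with $V$ simplices and bounded vertex degree, and for all triangulations when $n=3$.
- Linear bounds are known for bordisms, over suitably enlarged groups, to a manifold on which the reference map is trivial [LW, CL, Li].

To my knowledge, no superlinear lower bound for $\operatorname{Fill}$ was known in any dimension. The closest result concerns a more restrictive filling problem: some bounded-degree $(8j-1)$-spheres bound no bounded-degree *ball* of less than quadratic size [MW, §2.1]. Its proof produces manifolds with $O(V)$ simplices and Pontryagin numbers of order $V^2$.

### New results

**Theorem A.** *Let $n\ge16$ be divisible by $4$. There are constants $c,C>0$ and closed connected oriented smooth $n$-manifolds $M_k$, $k\geq 1$, each bounding a compact oriented smooth manifold, such that*
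$$\Delta(M_k)\le Ck,\qquad \operatorname{Fill}(M_k)\ge ck^2 .$$

So the answer to the Problem is negative. No bound $O(\Delta(M)^{2-\varepsilon})$ holds, and the theorem of [MW] fails without its hypothesis on vertex degrees. Theorem A does not decide the Riemannian conjecture or the unoriented PL problem.

The lower bound comes from a general obstruction. Let $L_j$ be the Hirzebruch classes. Call a real cohomology class *integral* if it comes from integral cohomology. Let $\|\Omega\|\in[0,\infty]$ be the Gromov norm of a real class $\Omega$, that is, the infimum of the sup norms of the singular cocycles representing it.

**Theorem B.** *Let $W$ be an oriented triangulated $(n+1)$-manifold with boundary $M$. Let $P,Q$ be monomials of positive degree in the $L_j$, with $\deg P+\deg Q=n$. Suppose that*
$$P(M)=\Omega+qu,$$
*where $\|\Omega\|<\infty$, the class $u$ is integral, and $q>0$. Then*
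$$\min\bigl\{q,\ |\langle \Omega\, Q(M),[M]\rangle|\bigr\}\le \|\Omega\|\,\exp\bigl(C(n)\sqrt{|W|}\bigr).$$

The same tools improve the two quadratic bounds of [MW, §2.1] to exponential ones.

**Theorem C.** *Let $n\ge 8$ be divisible by $4$. There are $c,C>0$ with the following properties.*

1. *For large $V$, the maximum absolute value of a Pontryagin number of a closed oriented triangulated $n$-manifold $X$ with $|X|\le V$ lies between $e^{cV}$ and $e^{CV}$.*
2. *There are triangulated $(n-1)$-spheres $S_k$ with $|S_k|\le Ck$ and vertex degrees at most $C$ such that, for each $D$ and all sufficiently large $k$, every triangulated ball with boundary $S_k$ and vertex degrees at most $D$ has at least $e^{ck}$ simplices.*

### The idea

The starting point is the Bockstein construction of Baas–Sullivan theory [Ba], which organizes Perlmutter's analysis of cobordism categories with singularities [Pe]. Passing to the singular stratum is a functor on cobordisms, and its homotopy fibre is the theory without that singularity. In particular, a null-cobordism of a singular manifold contains a null-cobordism of its singular stratum.

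We apply this idea to manifolds that have no topological singularities. An open simplex has a neighbourhood of the Baas–Sullivan form (open simplex) $\times$ cone(link). In a null-cobordism with $V$ simplices, we declare a simplex singular if its link has more than $\sqrt V$ top simplices. There are only $O(\sqrt V)$ singular simplices, and we show that characteristic cycles are carried by them up to an error $e^{O(\sqrt V)}$. Every relative cycle in this singular set is a null-homology of its own boundary. This imposes conditions on $M$ beyond the vanishing of its characteristic numbers. We carry out this Bockstein argument on chains, so no theorem of [Pe] is needed.

The examples are assembled from plumbings like those in [MW, §2.1], with the twisting amplified by repeated doubling.

## 2. Conventions and standard facts

The letters $c,C$ denote positive constants that depend only on the dimension and may change from line to line. The *degree* $\deg\tau$ of a simplex is the number of top simplices containing it. Chains carry the $\ell^1$ norm and cochains the sup norm. We use the following classical results.

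**(F1) Characteristic classes.** PL manifolds have rational classes $L_j$, which are characteristic classes of the stable tangent bundle. They restrict to boundaries and to codimension-zero submanifolds, and the total class is multiplicative for products [MM].

Suppose $X^m$ is closed and oriented, $m\ge 8j+2$, and $f:X\to S^{m-4j}$ is simplicial. The preimage $X_0$ of an interior point of a top simplex is a closed oriented $4j$-manifold, and
$$\operatorname{sign}(X_0)=\pm\langle f^*s\cdot L_j(X),[X]\rangle,$$
where $s$ is the orientation class of the sphere (Thom, Rokhlin–Švarc; see [MS, §20]).

**(F2) Cohomotopy.** If $K$ is a finite complex of dimension at most $2d-2$, every class in $H^d(K;\mathbb Z)$ has a nonzero multiple of the form $g^*s$ for some $g:K\to S^d$ (Serre; see [MS, §20]).

**(F3) Block bundles.** Block bundles over balls are trivial, and $G_3/\widetilde{PL}_3\to G/PL$ is a homotopy equivalence [RS68].

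**(F4) Spheres and smoothings.** A closed PL manifold of dimension at least $6$ that is a homotopy sphere is a PL sphere [RS72]. A PL manifold is smoothable if its stable tangent bundle lifts to $BO$ [HM]. The groups $\pi_i(PL/O)$ are finite, as are the groups $\Theta_i$ of smooth homotopy spheres for $i\ge5$ [KM, MM].

**(F5) Cobordism.** If all Pontryagin numbers of a closed oriented smooth manifold $N$ vanish, then $N\sqcup N$ bounds a compact oriented smooth manifold (Thom and Wall; see [Wa]).

**(F6) The Gromov norm.** This norm is subadditive, is submultiplicative for cup products, and does not increase under pullback. The orientation class of a closed surface $\Sigma$ of genus $2$ has finite norm [G82]. Hence so does that of $\Sigma\times\Sigma$.

## 3. The size of characteristic cycles

We first show that a single $L$-class has a small dual cycle in every triangulation.

**Lemma 1.** *Let $X$ be a closed oriented triangulated $m$-manifold and let $0<4j\le m$. Then $L_j(X)\cap[X]$ is represented by a real simplicial cycle of norm at most $C|X|$.*

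*Proof.* Put $d=m-4j$. Order the vertices of $X$ and orient its simplices accordingly.

*Step 1.* Assume $m\ge 8j+2$, or equivalently $m\le 2d-2$. Let $v$ be a real simplicial $d$-cocycle with $\|v\|_\infty\le1$ whose class is integral. We claim that
$$|\langle [v]\, L_j(X),[X]\rangle|\le C|X|. \tag{1}$$

Choose a real cochain $w$ such that $v+\delta w$ has integer values. Then
$$v'=v+\delta(w-\lfloor w\rfloor)$$
is an integer cocycle, is cohomologous to $v$, and satisfies $\|v'\|_\infty\le d+2$.

Define a finite semisimplicial complex $K$ as follows. For $i\le m$, its $i$-simplices are the integer $d$-cocycles of norm at most $d+2$ on the standard $i$-simplex. The face maps are restrictions. The complex $K$ carries a tautological $d$-cocycle $\iota$, and $v'$ defines a semisimplicial map $f:X\to K$ with $f^*\iota=v'$.

By (F2) there is $g:K\to S^d$ with $g^*s=r[\iota]$ for some integer $r\ne0$. We may take $g$ to be simplicial on an iterated barycentric subdivision $\operatorname{sd}^tK$, with $t\ge2$. The data $K,g,r,t$ depend only on $m$ and $j$.

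The map $gf$ is simplicial on $\operatorname{sd}^tX$. A generic point preimage $X_0$ is a cell complex with at most one convex cell for each simplex of $\operatorname{sd}^tX$. Its Betti numbers, and hence $|\operatorname{sign}X_0|$, are at most $C|X|$. Now (F1) gives (1).

*Step 2.* Drop the assumption on $m$. Let $v$ be a nonzero integer $d$-cocycle on $X$, and put $N=\|v\|_\infty$. Consider
$$\widehat X=X\times S^1\times S^{m+1},$$
where the circle has $3N$ edges and the last factor is the boundary of a simplex. The standard product triangulation satisfies $|\widehat X|\le CN|X|$.

Represent the orientation class of the circle by the cocycle with value $1/(3N)$ on each positively oriented edge. Represent that of $S^{m+1}$ by the indicator of one top simplex. The Alexander–Whitney product of $v$ with these two cocycles has sup norm at most $1$, and its class is integral.

Since $\dim\widehat X=2m+2\ge8j+2$, Step 1 applies to $\widehat X$. The class $L_j(\widehat X)$ is pulled back from $X$, so
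$$|\langle [v]\,L_j(X),[X]\rangle|\le C|X|\,\|v\|_\infty. \tag{2}$$
By scaling and the density of rational cocycles, (2) holds for all real cocycles $v$.

By the Hahn–Banach theorem, the functional in (2) extends to all $d$-cochains with norm at most $C|X|$. The extension is evaluation on a chain $z$ with $\|z\|_1\le C|X|$. It vanishes on coboundaries, so $z$ is a cycle. Its values on cocycles show that $z$ represents $L_j(X)\cap[X]$. ∎

To multiply these classes we need an elementary estimate.

**Lemma 2.** *Let $F$ be a matrix with entries in $\{0,\pm1\}$ and at most $s$ columns. Suppose that every row, or that every column, has at most $\kappa$ nonzero entries, where $\kappa\geq 1$. Then:*

1. *there is a real matrix $G$ with $FGF=F$ and $\ell^1$ operator norm at most $s\kappa^s$;*
2. *$\ker F$ is spanned over $\mathbb R$ by integer vectors of $\ell^1$ norm at most $s\kappa^s$.*

*Proof.* We may assume $F\neq0$. By Hadamard's inequality every minor has absolute value at most $\kappa^s$. Choose a nonsingular square submatrix $F_0$ of maximal size, and let $G$ be $F_0^{-1}$ extended by zeros.

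The chosen columns span the image of $F$, so $FGF=F$. Since $|\det F_0|\ge1$, Cramer's rule bounds the entries of $G$ by $\kappa^s$. This proves the first assertion.

The kernel is spanned by the vectors $\det(F_0)(e_i-GFe_i)$, where $i$ runs over the remaining columns. By Cramer's rule their nonzero entries are minors of $F$, up to sign. This proves the second assertion. ∎

The next proposition says that large coefficients of a characteristic cycle can be confined to simplices of large degree. It serves as a quantitative substitute for the local formulas of Levitt and Rourke [LR].

**Proposition 3.** *Let $X$ be a closed oriented triangulated $m$-manifold, and let $Q$ be a monomial in the $L_j$ with $0<\deg Q\le m$. Then $Q(X)\cap[X]$ is represented by a real simplicial cycle $\gamma=\sum\gamma_\tau\tau$ such that*
$$|\gamma_\tau|\le |X|^C e^{C\deg\tau}\quad\text{for all }\tau. \tag{3}$$

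*Proof.* We use the dual cell decomposition of $X$. The closed cell $\tau^*$ dual to $\tau$ is a ball. Its faces are the cells $\sigma^*$ with $\sigma\supseteq\tau$. There are at most $2^{m+1}\deg\tau$ of these, and each satisfies $\deg\sigma\le\deg\tau$.

Cellular cochains of this decomposition are, up to signs, simplicial chains of $X$, and this identification induces Poincaré duality. By Lemma 1, each $L_j(X)$ is represented by a cellular cocycle of sup norm at most $C|X|$. It remains to bound cup products.

*A contraction of each cell.* Each dual cell is a facet of at most $m+1$ dual cells. So the boundary matrices of $C_*(\tau^*;\mathbb R)$ have at most $m+1$ nonzero entries in each row. Applying Lemma 2 in each degree gives an operator $G$ of degree $1$ on this complex with
$$\partial G\partial=\partial,\qquad \|G\|\le e^{C\deg\tau}.$$

Let $\pi$ be the chain map that sends every vertex of $\tau^*$ to one chosen vertex and vanishes in positive degrees. Since $\tau^*$ is acyclic, the image of $1-G\partial-\pi$ consists of boundaries. Therefore $\eta=G(1-G\partial-\pi)$ satisfies
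$$\partial\eta=1-G\partial-\pi,\qquad \eta\partial=G\partial,$$
and so $\partial\eta+\eta\partial=1-\pi$. On $C_*(\tau^*)\otimes C_*(\tau^*)$, the operator $E_\tau=\eta\otimes1+\pi\otimes\eta$ then satisfies
$$\partial E_\tau+E_\tau\partial=1-\pi\otimes\pi,\qquad \|E_\tau\|\le e^{C\deg\tau}.$$

*A diagonal approximation.* Put $\nabla v=v\otimes v$ for vertices $v$ of the dual complex. For higher-dimensional cells, define inductively
$$\nabla\tau^*=E_\tau(\nabla\partial\tau^*).$$
The chain $\nabla\partial\tau^*$ is a cycle killed by $\pi\otimes\pi$, so $\partial\nabla\tau^*=\nabla\partial\tau^*$. Thus $\nabla$ is an augmentation-preserving chain map that carries each cell $\tau^*$ into $\tau^*\times\tau^*$. By the acyclic carrier theorem it computes cup products.

Moreover,
$$\|\nabla\tau^*\|_1\le e^{C\deg\tau}\sum_{\sigma^*\text{ a facet of }\tau^*}\|\nabla\sigma^*\|_1 .$$
The induction on dimension has at most $m$ steps, so $\|\nabla\tau^*\|_1\le e^{C\deg\tau}$.

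It follows that if two cellular cochains satisfy a bound of the form (3), then so does their cup product, with a larger $C$. Since $Q$ has at most $m/4$ factors, the proposition follows. ∎

## 4. Proof of Theorem B

Subdivide $W$ barycentrically once, so that $M$ is a full subcomplex. The double $X=W\cup_M W^-$ is then a closed oriented triangulated $(n+1)$-manifold. Put $V=|X|\le C|W|$ and $p=\deg P$.

**A functional on cycles.** For a real simplicial $(p+1)$-cycle $y$ in $X$, let $y_+$ be its part on the simplices of $W$. Put
$$b(y)=\partial y_+=-\partial(y-y_+).$$
This is a $p$-cycle in $W\cap W^-=M$. It represents the image of $[y]$ under
$$H_{p+1}(X)\to H_{p+1}(X,W^-)\cong H_{p+1}(W,M)\xrightarrow{\ \partial\ }H_p(M).$$
Define the linear functional $\phi(y)=\langle\Omega,[b(y)]\rangle$. It has three properties.

First, $\|b(y)\|_1\le(p+2)\|y\|_1$, so
$$|\phi(y)|\le(p+2)\,\|\Omega\|\,\|y\|_1. \tag{4}$$

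Second, $b(y)$ bounds in $W$, and $P(M)$ is the restriction of $P(W)$. Hence $\langle P(M),[b(y)]\rangle=0$, which gives $\phi(y)=-q\langle u,[b(y)]\rangle$. In particular,
$$\phi(y)\in q\mathbb Z\quad\text{for every integer cycle }y. \tag{5}$$

Third, let $\gamma$ be the cycle given by Proposition 3 for $Q$ and $X$. It has dimension $n+1-\deg Q=p+1$. The displayed maps send $Q(X)\cap[X]$ to $Q(W)\cap[W,M]$, and then to $\pm Q(M)\cap[M]$. Thus
$$|\phi(\gamma)|=|\langle\Omega\,Q(M),[M]\rangle|. \tag{6}$$

**The singular stratum.** Let $\mathcal S$ be the set of $(p+1)$-simplices of $X$ of degree greater than $\sqrt V$. The degrees of all $(p+1)$-simplices sum to $\binom{n+2}{p+2}V$. Hence
$$\#\mathcal S\le C\sqrt V.$$
Write $\gamma=\gamma_{\mathcal S}+\gamma'$, where $\gamma_{\mathcal S}$ is the part of $\gamma$ on $\mathcal S$. By (3),
$$\|\gamma'\|_1\le CV\cdot V^Ce^{C\sqrt V}\le e^{C\sqrt V}.$$

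Let $F:\mathbb R^{\mathcal S}\to C_p(X;\mathbb R)$ be the restriction of the boundary operator. Its matrix has at most $C\sqrt V$ columns, each with $p+2$ nonzero entries. Take $G$ from Lemma 2, so that $\|G\|\le e^{C\sqrt V}$. Since $F\gamma_{\mathcal S}=-\partial\gamma'$, we may put
$$z=\gamma_{\mathcal S}-GF\gamma_{\mathcal S}=\gamma_{\mathcal S}+G\partial\gamma'.$$
Then $z\in\ker F$, and
$$\|\gamma-z\|_1=\|\gamma'-G\partial\gamma'\|_1\le e^{C\sqrt V}. \tag{7}$$
By Lemma 2, $\ker F$ is spanned by integer cycles $y_i$ with $\|y_i\|_1\le e^{C\sqrt V}$.

**Conclusion.** If $\phi(y_i)\ne0$ for some $i$, then (5) and (4) give
$$q\le|\phi(y_i)|\le\|\Omega\|e^{C\sqrt V}.$$
Otherwise $\phi$ vanishes on $\ker F$, so $\phi(z)=0$. Then (6), (4) and (7) give
$$|\langle\Omega\,Q(M),[M]\rangle|=|\phi(\gamma-z)|\le\|\Omega\|e^{C\sqrt V}.$$
In either case the asserted inequality holds. ∎

## 5. Small manifolds with highly divisible Pontryagin classes

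Define classes $\ell_j$ of degree $4j$ by
$$1+L_1+L_2+\cdots=\exp(\ell_1+\ell_2+\cdots).$$
For example, $L_1=\ell_1$ and $L_2=\ell_2+\ell_1^2/2$. The $\ell_j$ generate the ring of rational Pontryagin classes, and they are additive for products of manifolds.

**Proposition 4.** *Fix $a_0\geq 1$. There is an integer $\lambda\ge1$ with the following property. For $1\le a,b\le a_0$ and $k\ge1$, put $q=\lambda2^k$ and $m=4a+4b$. There is a closed oriented triangulated $m$-manifold*
$$A=A_{a,b}(k)=Y\cup\operatorname{cone}(\partial Y)$$
*such that:*

1. *$Y$ is smoothable, and $\partial Y$ is a PL sphere;*
2. *$|A|=O(k)$, and the vertex degrees of $Y$ are bounded independently of $k$;*
3. *$H^*(A;\mathbb Z)$ has a basis $1,x,y,xy$, where $\deg x=4a$, $\deg y=4b$, $x^2=y^2=0$ and $\langle xy,[A]\rangle=1$;*
4. *$\sum_{j<a+b}\ell_j(A)=qx+qy$.*

*Proof.* All discs below are cubes.

*Step 1: a twisted handle.* The homotopy groups of $BG$ are finite. So (F3) implies that the image of $\pi_{4a}(B\widetilde{PL}_3)$ has finite index in $\pi_{4a}(BPL)$. By (F4) the same holds for the image of $\pi_{4a}(BO)$, on which $L_a$ is nonzero.

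Hence there is a block bundle with fibre $D^3$ over $S^{4a}$ that is stably a vector bundle and has $L_a\ne0$. Taking multiples, we arrange that its total space $E_a$ satisfies
$$\langle L_a(E_a),[S^{4a}]\rangle=\lambda,$$
with the same positive integer $\lambda$ for all $a\le a_0$.

Put $J_a=D^{4a}\times D^3$ and $R_a=S^{4a-1}\times D^3\subset\partial J_a$. The bundle is trivial over each hemisphere. Thus
$$E_a=Z_a\cup_{\theta_a}J_a,$$
where $Z_a$ is a PL $(4a+3)$-ball and $\theta_a:R_a\to\partial Z_a$ is a PL embedding.

*Step 2: doubling.* Take two parallel copies of the core disc of $J_a$, oriented alike, and form their oriented boundary connected sum along an arc in the interior of $R_a$. This gives a properly embedded, locally flat $4a$-disc with boundary in the interior of $R_a$. It represents twice the generator of $H_{4a}(J_a,R_a)$.

A regular neighbourhood of this disc is its product with $D^3$. We therefore obtain a PL embedding
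$$\psi_a:J_a\to J_a,\qquad \psi_a^{-1}(R_a)=R_a,$$
which induces multiplication by $2$ on $H_{4a}(J_a,R_a)$. Set
$$\theta_{a,k}=\theta_a\circ(\psi_a|_{R_a})^k,\qquad U_{a,k}=Z_a\cup_{\theta_{a,k}}J_a .$$

The manifold $U_{a,k}$ is a union of two balls meeting in $R_a\simeq S^{4a-1}$, so $U_{a,k}\simeq S^{4a}$. The identity on $Z_a$ and $\psi_a^k$ on $J_a$ define a codimension-zero embedding $U_{a,k}\to E_a$. It has degree $2^k$ on $H_{4a}$. Consequently $L_a(U_{a,k})$ takes the value $q$ on a generator, and the stable tangent bundle of $U_{a,k}$ lifts to $BO$.

*Step 3: plumbing.* The boundary of the ball $D^{4a}\times D^{4b}$ contains the disjoint regions
$$S^{4a-1}\times\tfrac12D^{4b}\cong R_a\times D^{4b-3},\qquad \tfrac12D^{4a}\times S^{4b-1}\cong R_b\times D^{4a-3}.$$
Glue the ball $Z_a\times D^{4b-3}$ to the first region using $\theta_{a,k}\times\mathrm{id}$. Glue the ball $Z_b\times D^{4a-3}$ to the second using $\theta_{b,k}\times\mathrm{id}$. Call the resulting PL manifold $Y$.

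Then $Y\simeq S^{4a}\vee S^{4b}$. The two homology generators $\alpha,\beta$ come from the codimension-zero submanifolds
$$U_{a,k}\times D^{4b-3},\qquad U_{b,k}\times D^{4a-3}.$$
By Step 2, the total $L$-class of $Y$ is $1+qx+qy$, where $x,y$ are dual to $\alpha,\beta$. The stable tangent bundle lifts to $BO$ over each wedge summand, so $Y$ is smoothable.

The class $\alpha$ is represented by $D^{4a}\times0$ together with a chain in the first attached ball. The class $\beta$ is represented by $0\times D^{4b}$ together with a chain in the second. These cycles meet transversely in one point, and we orient $Y$ so that $\alpha\cdot\beta=1$. If $a=b$, each class can be displaced from itself in the disc factor $D^{4a-3}$, so $\alpha\cdot\alpha=\beta\cdot\beta=0$.

Thus $H_i(Y)\to H_i(Y,\partial Y)$ is an isomorphism for $0<i<m$, and $\partial Y$ is an integral homology sphere.

The boundary $\partial Y$ consists of three pieces: the boundary spheres of the three balls, with the interiors of the gluing regions removed. These regions are product neighbourhoods of spheres of codimension at least $4$. So each piece is simply connected by general position. The pieces are glued in a chain along copies of the connected manifold $S^{4a-1}\times S^{4b-1}$. By van Kampen's theorem $\partial Y$ is simply connected. Since $m-1\ge7$, it is a PL sphere by (F4). This proves (1) of the proposition and shows that $A$ is a PL manifold.

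Restriction $H^i(A)\to H^i(Y)$ is an isomorphism for $i<m$, and products of positive-degree classes vanish in $Y$. Together with the intersection numbers above, this proves assertions (3) and (4).

*Step 4: counting simplices.* Attach a collar $R_a\times[0,1]$ to $Z_a$ along its bottom, using any PL embedding $\theta:R_a\to\partial Z_a$. The result is PL homeomorphic to $Z_a$ by a map that takes each top point $(w,1)$ to $\theta(w)$.

By induction, $U_{a,k}$ is therefore a chain consisting of $Z_a$, then $k$ copies of $R_a\times[0,1]$, then $J_a$. The first collar is attached by $\theta_a$. Each later piece is attached to the top of the preceding collar by the same map $\psi_a|_{R_a}$.

It follows that $Y$ is a chain of $2k+3$ pieces. The pieces and gluing maps come from a finite list independent of $k$, and the gluing regions within each piece are disjoint.

Triangulate each model piece so that its gluing regions are subcomplexes. At a junction the gluing region $R$ receives two PL triangulations, and only finitely many such pairs occur. For each pair, fix a triangulation of $R\times[0,1]$ that restricts to them at the two ends. To obtain one, put a common subdivision at the middle level and cone the prisms on either side inductively.

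Insert these cylinders at the junctions. This does not change the PL manifold. After one barycentric subdivision we have a simplicial triangulation of $Y$ with $O(k)$ simplices and bounded vertex degrees. Coning off the boundary adds $O(k)$ simplices. This proves assertion (2). ∎

For a closed oriented manifold $N$, define
$$\Phi(N)=\Bigl\langle\exp\Bigl(\sum_jt_j\ell_j(N)\Bigr),[N]\Bigr\rangle\in\mathbb Q[t_1,t_2,\dots].$$
This polynomial records all Pontryagin numbers. It is additive for disjoint unions and connected sums, and multiplicative for products. Its value at $t_1=t_2=\dots=1$ is the signature.

By Proposition 4, $\Phi(A_{a,b})$ is $q^2t_at_b$ plus a multiple of $t_{a+b}$; this includes the case $a=b$. The cohomology ring shows that the signature is zero. Hence
$$\Phi(A_{a,b})=q^2(t_at_b-t_{a+b}). \tag{8}$$

## 6. Proof of Theorem A

Apply Proposition 4 with $a_0=3$, and keep the notation $q=\lambda 2^k$.

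**Smooth building blocks.** Let $h$ be a common multiple of the orders of $\Theta_7$, $\Theta_{11}$ and $\Theta_{15}$. For $a+b\le4$, let $\widehat A_{a,b}$ be the connected sum of $h$ copies of $A_{a,b}(k)$.

This manifold is smoothable. Indeed, after smoothing $Y$, the boundary connected sum of $h$ copies of $Y$ has the standard smooth sphere as its boundary. Capping it with a disc gives a smooth manifold of PL type $\widehat A_{a,b}$.

Put $\nu=8h$. We use two further smooth manifolds, both independent of $k$.

- Let $B_1$ be the connected sum of $\Sigma\times\Sigma$ and $\nu$ copies of $\mathbb{CP}^2$.
- Let $B_2$ be the boundary connected sum of $h$ copies of Milnor's $8$-dimensional $E_8$ plumbing, capped with a disc.

Both have signature $\nu$, and $B_2$ is $3$-connected. Thus
$$\Phi(B_1)=\nu t_1,\qquad \Phi(B_2)=\nu t_2,\qquad L_1(B_1)=\nu\mu,\qquad L_1(B_2)=0,$$
where $\mu$ is the orientation class of $B_1$. There is a degree-one map $B_1\to\Sigma\times\Sigma$, so $\|\mu\|<\infty$ by (F6).

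**The examples in dimension 16.** Consider
$$N=(\widehat A_{1,2}\times B_1)\ \sqcup\ \nu\widehat A_{1,3}\ \sqcup\ -(\widehat A_{1,1}\times B_2)\ \sqcup\ -\nu\widehat A_{2,2}.$$
Here a coefficient $\nu$ means $\nu$ disjoint copies, and a minus sign reverses the orientation. By (8),
$$\Phi(N)=\nu hq^2\bigl[(t_1t_2-t_3)t_1+(t_1t_3-t_4)-(t_1^2-t_2)t_2-(t_2^2-t_4)\bigr]=0 .$$
By (F5), $N\sqcup N$ is a smooth oriented boundary. Let $M$ be the connected sum of all components of $N\sqcup N$. Then $M$ is also a smooth oriented boundary.

The number of summands is independent of $k$, and in each product one factor is independent of $k$. Hence $\Delta(M)\le Ck$.

For $i=1,2$, let $f_i:M\to B_1$ be the collapse onto the $i$th summand of type $\widehat A_{1,2}\times B_1$, followed by projection. Put
$$\omega=\nu(f_1^*\mu+f_2^*\mu).$$
This class is integral, and $\|\omega\|\le2\nu\|\mu\|$, a bound independent of $k$. Also $\omega^2=0$, because $\mu^2=0$ and positive-degree classes from different summands have product zero.

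The group $H^4(M)$ is the direct sum of the corresponding groups of the summands, and $L_1(M)$ is the sum of their $L_1$-classes. By Proposition 4, each $L_1(\widehat A_{a,b})$ is $q$ times an integral class. Therefore
$$L_1(M)=\omega+qu_0\quad\text{with }u_0\text{ integral}. \tag{9}$$

On $A_{1,2}$ we have $L_1=qx$ and $L_2=qy$. The product of $\mu$ with any positive-degree class of $B_1$ is zero. Hence
$$\langle\omega\,L_1(M)L_2(M),[M]\rangle=2\nu\,\langle L_1L_2,[\widehat A_{1,2}]\rangle=2\nu hq^2. \tag{10}$$

**The lower bound.** Write $n=16+4r$ with $r\ge0$, and let
$$M_k=M\times B_1^{\,r}.$$
This is a connected smooth oriented boundary with $\Delta(M_k)\le Ck$. Let $\mu_1,\dots,\mu_r$ be the orientation classes of the new factors, pulled back to $M_k$. Take
$$P=L_1^{r+1},\qquad Q=L_1L_2,$$
$$\Omega=(\omega+\nu\mu_1+\dots+\nu\mu_r)^{r+1}=(r+1)!\,\nu^r\,\omega\,\mu_1\cdots\mu_r .$$

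Then $\deg P+\deg Q=n$. By (9) and the binomial theorem, $P(M_k)-\Omega$ is $q$ times an integral class. By (F6), $\|\Omega\|\le C$. By (10),
$$\langle\Omega\,Q(M_k),[M_k]\rangle=2\,(r+1)!\,\nu^{r+1}hq^2\ge q .$$

These properties do not depend on a triangulation of $M_k$. So Theorem B applies to every oriented triangulated manifold $W$ whose boundary is PL homeomorphic to $M_k$. It gives
$$2^k\le q\le Ce^{C\sqrt{|W|}}.$$
Hence $|W|\ge ck^2$. ∎

## 7. Proof of Theorem C

Every Pontryagin number is a fixed linear combination of the numbers $\langle Q(X),[X]\rangle$, where $Q$ runs over the monomials of degree $n$ in the $L_j$. Summing (3) over the vertices of $X$ gives
$$|\langle Q(X),[X]\rangle|\le |X|^C\exp\bigl(C\max_v\deg v\bigr). \tag{11}$$
Since $\deg v\le|X|$, this proves the upper bound in part 1.

For the lower bound, take $A=A_{1,n/4-1}(k)=Y\cup\operatorname{cone}(\partial Y)$. It has at most $Ck$ top simplices. By (8), one of its Pontryagin numbers has absolute value at least $c4^k$.

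For part 2, let $S_k=\partial Y$. Proposition 4 gives the required bounds on its size and vertex degrees. Suppose $B$ is a triangulated ball with boundary $S_k$ and vertex degrees at most $D$.

By the Alexander trick, $Y\cup B$ is PL homeomorphic to $A$. Its barycentric subdivision is a simplicial triangulation with at most $C(k+|B|)$ top simplices, and with vertex degrees bounded in terms of $n$ and $D$. So (11) gives
$$4^k\le C_D\,(k+|B|)^C,$$
where $C_D$ depends only on $n$ and $D$. Therefore $|B|\ge e^{ck}$ for all sufficiently large $k$. ∎
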